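# Generic finite-time blow-up in a phase field tumor growth model with chemotaxis and in the three-dimensional Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a relaxed Cahn–Hilliard model of tumor growth with the quartic potential and a Keller–Segel nutrient flux, in an arbitrary smooth bounded domain of $\mathbb R^3$. For every chemotactic sensitivity, every smooth initial tumor and every $T>0$, an open dense set of initial nutrient distributions admits no strong solution up to time $T$, whatever admissible therapy is applied. The same proof gives generic finite-time blow-up for the fully parabolic Keller–Segel system, without any symmetry. The main tool is a sublinear lower bound for the free energy. It rests on the fact that a nearly stationary filament cannot carry a mass appreciably larger than $8\pi$ per unit length.

## 1 Introduction

Phase field models describe a tumor by an order parameter $\varphi$, with chemical potential $\mu$, coupled to a nutrient concentration $\sigma$. A theory of optimal therapy for such a model requires the state to exist throughout the treatment. We show that this fails for most initial nutrient distributions when the usual quartic potential is combined with the usual chemotactic flux.

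Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain, and put $Q_t:=\Omega\times(0,t)$, $Q:=Q_T$, $\Sigma:=\partial\Omega\times(0,T)$. The *state system* is

$$\alpha\partial_t\mu+\partial_t\varphi-\Delta\mu=S_1\quad\text{in }Q,\tag{1.1}$$
$$\beta\partial_t\varphi-\Delta\varphi+F'(\varphi)=\mu+\chi\sigma\quad\text{in }Q,\tag{1.2}$$
$$\partial_t\sigma-\Delta\sigma+\chi\operatorname{div}(\sigma\nabla\varphi)=S_2\quad\text{in }Q,\tag{1.3}$$
$$\partial_{\mathbf n}\mu=\partial_{\mathbf n}\varphi=\partial_{\mathbf n}\sigma=0\ \text{ on }\Sigma,\qquad(\mu,\varphi,\sigma)(0)=(\mu_0,\varphi_0,\sigma_0).\tag{1.4}$$

Here $\alpha,\beta$ are relaxation parameters, $\chi$ is the chemotactic sensitivity, and $F$ is a double-well potential. The sources $S_1,S_2$ contain proliferation, consumption and the controls.

Colli, Signori and Sprekels [7] treated the system with $\chi\Delta\varphi$ in place of $\chi\operatorname{div}(\sigma\nabla\varphi)$. They obtained global strong solutions and second-order optimality conditions, both for the logarithmic potential and for
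$$F_{\rm reg}(r)=\tfrac14(1-r^2)^2 .$$
That linear coupling does not keep $\sigma$ nonnegative, which led Rocca, Schimperna and Signori [15] to (1.3). They used a logistic source to guard against blow-up, and a singular potential to make the energy coercive. Control and fluid coupling were studied in [9, 10]. Lasarzik, Rocca and Schimperna [11] constructed very weak solutions without the logistic term, and regard a singular potential as almost compulsory. We know of no earlier proof that solutions actually blow up.

The same question arises for the fully parabolic Keller–Segel system with Neumann conditions,
$$\partial_tu=\Delta u-\operatorname{div}(u\nabla v),\qquad\beta\partial_tv=\Delta v-v+u.\tag{1.5}$$
Winkler [18] proved finite-time blow-up for a dense set of *radial* data in a *ball*, by bounding the negative energy by a sublinear power of its dissipation. The extensions [3, 5] also rely on radial symmetry. For general data in the whole space, [2] gives a concentration result. To our knowledge, generic finite-time blow-up in general three-dimensional domains has not been proved. We obtain it for both (1.1)–(1.4) and (1.5), perturbing only the initial density.

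We follow Winkler's strategy of deriving a superlinear differential inequality for the energy. Without symmetry a new obstruction appears, because mass can concentrate on curves. A stationary filament with mass $8\pi$ per unit length has $v\approx2\ln u$, so its large entropy cancels its large interaction energy. We must therefore prove $v\le2\ln u$, up to small errors and with the exact constant $2$, for every nearly stationary state.

Several tools are adapted from other work. These are the symmetrization of the interaction term [16], monotonicity formulas [8, 14], their averaging over the center as in interaction Morawetz estimates [6], and truncation estimates [1]. The reduction to neighborhoods of lines is modeled on cone splitting and neck analysis for harmonic maps [4, 13].

Section 2 states the results. Section 3 contains the analysis of filaments, Section 4 the energy inequality, and Section 5 the proofs of blow-up.

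The letter $c$ denotes positive constants that may change from line to line, and $A\lesssim B$ means $A\le cB$. We write $\|\cdot\|$ for the $L^2$ norm, $B_r:=B_r(0)$, and $\rho(A):=\int_A\rho$.

## 2 General Setting and Main Results

We make the following assumptions, with a fixed constant $C_0$.

**(A1)** $\alpha,\beta,\chi>0$ and $F=F_{\rm reg}$.

**(A2)** $\mu_0,\varphi_0\in C^\infty(\overline\Omega)$ have zero normal derivative.

**(A3)** $|S_1|\le C_0(1+|\mu|+|\varphi|+\sigma)$ and $-C_0\sigma\le S_2\le C_0(1+\sigma)$ a.e. in $Q$.

Condition (A3) admits the proliferation and drug terms in the phase equation of [7], linear consumption, and a bounded nonnegative nutrient supply. The controls may be of open-loop or feedback type.

**Definition 2.1.** A *strong solution* on $[0,T]$ has all its components in $W^{1,6}(0,T;L^6(\Omega))\cap L^6(0,T;W^{2,6}(\Omega))$, satisfies the system almost everywhere, and has $\sigma>0$ (for (1.5), $u>0$) in $\overline Q$.

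Let $L^p_+$ denote the nonnegative cone of $L^p(\Omega)$.

**Theorem 2.2 (Generic blow-up).** *Assume (A1)–(A2), and let $T>0$ and $p>1$. Let $\mathcal D_T$ be the set of all $\sigma_0$ for which (1.1)–(1.4) has a strong solution on $[0,T]$ with some sources satisfying (A3).*

*(i) For every $\bar\sigma\in L^p_+$ and $x_0\in\Omega$ there are $\delta,C>0$ such that every $\sigma_0\in\mathcal D_T$ with $\|\sigma_0-\bar\sigma\|_p<\delta$ satisfies*
$$\int_{\Omega\cap B_r(x_0)}\sigma_0\le Cr^{1/3}\quad\text{for all }r>0.\tag{2.1}$$

*(ii) If $p<9/8$, then $\mathcal D_T$ is nowhere dense in $L^p_+$.*

**Theorem 2.3 (Keller–Segel system).** *Let $\beta>0$, and let $v_0\in C^\infty(\overline\Omega)$ have zero normal derivative. Then (i) and (ii) hold for the set of all $u_0$ such that (1.5) has a strong solution on $[0,T]$ with data $(u_0,v_0)$.*

For the unrelaxed model of [11, 15] we obtain an energy criterion, for small mass only. Put
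$$\mathcal F:=\int_\Omega\Big(\tfrac12|\nabla\varphi|^2+F(\varphi)+\sigma(\ln\sigma-1)-\chi\sigma\varphi\Big).$$

**Theorem 2.4 (Unrelaxed system).** *Let $\alpha=\beta=0$, $\chi>0$, $S_1=S_2=0$ and $F=F_{\rm reg}$. There are $m_*,K,C,\gamma>0$ with the following property. If a smooth solution on $[0,T]$ satisfies $\sigma>0$, $\int_\Omega\sigma_0\le m_*$, $|\int_\Omega\varphi_0|\le|\Omega|$ and $\mathcal F(0)\le-K$, then $T\le C|\mathcal F(0)|^{-\gamma}$.*

**Remark 2.5.** (i) Suppose that the sources are locally Lipschitz functions of the state and that $\sigma_0$ is smooth, positive and compatible with (1.4). The usual contraction argument then gives a unique maximal strong solution. Parabolic regularity, applied to (1.1)–(1.2) and then to (1.3), continues it as long as $\sigma$ is bounded. Hence $\sigma_0\notin\mathcal D_T$ implies that $\sigma$ becomes unbounded by time $T$. The same applies to (1.5).

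(ii) Data as in Theorem 2.4 exist for every mass in $(0,m_*]$. Put half of the mass in a bump of width $r$, and let $\varphi_0$ be a bump of width $r$ and height $r^{-1/4}$ at the same place. Then $\mathcal F(0)\to-\infty$ as $r\to0$.

## 3 Self-Attracting Densities Close to Equilibrium

In this section all constants are absolute, $L$ is large, and $\varepsilon:=10^{-5}$. Let $0\le\rho\in L^\infty(\mathbb R^3)$ vanish outside $B_4$, let $U:=\rho*(4\pi|x|)^{-1}$, and let $0\le\nu\in L^1(\mathbb R^3)$. For a Lipschitz vector field $X$ set
$$K_X(x,y):=\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^3},\qquad\mathcal T(v,X):=\int\Big(\tfrac12|\nabla v|^2\operatorname{div}X-\nabla v\cdot(\nabla X)\nabla v\Big).$$
If $X$ has compact support, symmetrization and integration by parts give
$$\mathcal P(X):=\frac1{8\pi}\iint\rho(x)\rho(y)K_X=-\int\rho\,\nabla U\cdot X=\mathcal T(U,X).\tag{3.1}$$
For a scalar function $\zeta$ we have
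$$K_{\zeta X}(x,y)=\zeta(y)K_X(x,y)+(\zeta(x)-\zeta(y))\frac{(x-y)\cdot X(x)}{|x-y|^3}.\tag{3.2}$$

We assume the following approximate form of the equilibrium condition $\nabla\rho=\rho\nabla U$.

**(B1)** $|\mathcal P(X)-\int\rho\operatorname{div}X|\le\int(|X|+L^{-20}|\nabla X|)\,\nu$ for all Lipschitz $X$ vanishing outside $B_3$.

**(B2)** $\rho\ln(2+\rho)\le\rho(U+L)+L^{-20}\nu$ a.e. in $B_3$.

**Theorem 3.1.** *Assume (B1)–(B2), and put $Z:=\int(\rho(U+L)+\nu)$. Every measurable $A\subset B_1$ satisfies*
$$\int_A\rho U\lesssim\big(\rho(A)^{1/4}+L^{-1/2}\big)Z.\tag{3.3}$$
*If $Z\le L^{1+\varepsilon}$, then also*
$$\int_{B_{1/2}}\rho\,\big(U-2\ln(2+\rho)\big)_+\lesssim L^{1-2\varepsilon}.\tag{3.4}$$

We write $I(A,A'):=\int_A\int_{A'}\rho(x)\rho(y)/|x-y|$ and $I(A):=I(A,A)$. The Newtonian kernel is positive definite, so $I(A,A')^2\le I(A)I(A')$.

Let $\varrho^*$ be the Hardy–Littlewood maximal function of $\varrho\ge0$. From $\ln(1+t)\le\sqrt t$ and the classical bound $\int_{\{\varrho^*>2\}}\varrho^*\lesssim\int\varrho\ln(2+\varrho)$ (see [17, Ch. I]) we get
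$$\varrho\ln(2+\varrho^*)\le\varrho\ln(2+\varrho)+\sqrt{\varrho\varrho^*},\qquad\Big(\int\sqrt{\varrho\varrho^*}\Big)^2\lesssim\int\varrho\,\int\varrho\ln(2+\varrho).\tag{3.5}$$

The first lemma says that a set of small mass has small self-energy.

**Lemma 3.2.** *Let $A\subset B_r(x_0)$, $B_{2r}(x_0)\subset B_3$, $\lambda\in[L^{-1},1]$ and $\rho(A)\le\lambda^2r$. Then*
$$I(A)\lesssim\lambda\int_{B_{2r}(x_0)}\big(\rho(U+L)+(r+L^{-10})\nu\big).$$

*Proof.* Put $\varrho:=\rho1_A$. For $x\in A$ let $t(x):=\sup\{t>0:\varrho(B_t(x))>\lambda t\}$, with $\sup\emptyset=0$. By Vitali's lemma, $O:=\bigcup_{x\in A}B_{t(x)}(x)$ is covered by balls whose radii sum to at most $5\rho(A)/\lambda\le5\lambda r$.

Let $O_j$ be the projection of $O$ on the $j$-th axis, and define $X_j(x):=|O_j\cap(-\infty,x_j)|$. Then $X$ is $1$-Lipschitz, $|X|\lesssim\lambda r$, and $K_X\ge0$. If $|x-y|<t(x)$, then $K_X(x,y)=1/|x-y|$. For the remaining $y$,
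$$\int_{|x-y|\ge t(x)}\frac{\varrho(y)}{|x-y|}\,dy\le\int_0^\infty\min\Big\{ct^2\varrho^*(x),\lambda,\frac{\rho(A)}t\Big\}\frac{dt}t\lesssim\lambda\ln\Big(2+\frac{\varrho^*(x)}\lambda\Big).$$
By (3.5) and (B2), it follows that
$$I(A)\le\int_A\int_A\rho\rho K_X+c\lambda\int_A\big(\rho(U+L)+L^{-20}\nu\big).$$

Choose a cutoff $\zeta$ equal to $1$ on $B_r(x_0)$ and vanishing outside $B':=B_{2r}(x_0)$, with $|\nabla\zeta|\lesssim1/r$. Then (3.2) and (B1), applied to $\zeta X$, yield
$$\int_A\int_A\rho\rho K_X\lesssim\rho(B')+(\lambda r+L^{-20})\nu(B')+\lambda\int_{B'}\rho U.$$
Since $\lambda L\ge1$, the assertion follows. ∎

The second lemma supplies the exact constants. We write $K_w\ge0$ for the kernel of the field $(x-w)/|x-w|$.

**Lemma 3.3.** *Let $\varrho\ge0$ be bounded with compact support, $\vartheta(t):=\varrho(B_t)/(4\pi t)$, and $|e|=1$. Then $\int\varrho/(4\pi|x|)=\int_0^\infty\vartheta\,dt/t$, and*
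$$\frac1{8\pi}\iint\varrho\varrho K_0\ge4\pi\int_0^\infty\vartheta^2\frac{dt}t,\qquad\frac1{8\pi}\iint_{(x\cdot e)(y\cdot e)<0}\frac{2\varrho(x)\varrho(y)}{(|x|+|y|)^2}\le2\pi\int_0^\infty\vartheta^2\frac{dt}t.$$

*Proof.* The identity is Fubini's theorem. Let $W$ be the Newtonian potential of $\varrho$. By approximation, (3.1) holds for $X=x/|x|$, so the first double integral, with its prefactor, equals $\int(\partial_rW)^2/|x|$. Since $\int_{\partial B_t}\partial_rW=-4\pi t\vartheta(t)$, the Cauchy–Schwarz inequality gives the first bound.

For the second, let $\ell_\pm(s):=\int_{\{\pm x\cdot e>0\}}\varrho\exp(-s|x|)$. The left-hand side equals
$$\frac1{2\pi}\int_0^\infty s\,\ell_+\ell_-\,ds\le\frac1{8\pi}\int_0^\infty\big(s(\ell_++\ell_-)\big)^2\frac{ds}s.$$
Now $s(\ell_++\ell_-)=4\pi\int_0^\infty\vartheta(t)(st)^2\exp(-st)\,dt/t$. This is a multiplicative convolution of $4\pi\vartheta$ with a kernel of integral one, and Young's inequality completes the proof. ∎

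*Proof of Theorem 3.1.* Estimate (3.3) is trivial if $\rho(A)>1$. Otherwise we apply Lemma 3.2 with $r=1$ and $\lambda=\max\{\rho(A)^{1/2},L^{-1}\}$, and use $I(A,\mathbb R^3)^2\lesssim I(A)Z$.

Now let $Z\le L^{1+\varepsilon}$, so that $\int\rho\le L^\varepsilon$. Put $N:=L^{1/1000}$.

**Good points.** Let $G$ be the set of all $w\in B_1\cap\operatorname{supp}\rho$ such that
$$\int_{B_t(w)}(\rho U+\nu)\le LN\rho(B_t(w))\quad\text{for all }t>0.\tag{3.6}$$
The weak type inequality for the centered maximal function with respect to the measure $\rho\,dx$ [12, Thm. 2.19] gives $\rho(B_1\setminus G)\lesssim Z/(LN)\le L^\varepsilon/N$. Hence, by (3.3),
$$\int_{B_1\setminus G}\rho U\lesssim L^{1-2\varepsilon}.\tag{3.7}$$

For $w\in G$, (3.6) implies $U(w)\le LN$ and $\int\nu/|x-w|\lesssim(LN)^2$. We test (B1) with $\zeta(x)(x-w)/\max\{|x-w|,t\}$, where $\zeta$ is a cutoff equal to $1$ on $B_2$. We then use (3.2) and let $t\to0$ by Fatou's lemma. Since $K_w(x,y)\lesssim1/|x-y|$ for $y\notin B_2$, we obtain
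$$\iint\rho\rho K_w\lesssim LN\quad\text{for all }w\in G.\tag{3.8}$$

**Reduction to the neighborhood of a line.** Let $\ell_{xw}$ be the line through $x$ and $w$, and set
$$\Gamma(x,w):=\int_{|y-x|<|w-x|}\rho(y)\frac{\operatorname{dist}(y,\ell_{xw})^2}{|y-x|^3}\,dy.$$
If $\phi$ is the angle between $x-w$ and $y-w$, then $K_w=(|x-w|+|y-w|)(1-\cos\phi)/|x-y|^3$. Since $1-\cos\phi\ge\frac12\sin^2\phi$, this gives $\int\rho(y)K_w(x,y)\,dy\ge\Gamma(x,w)/(4|x-w|)$. Thus (3.8) yields
$$\int\rho(x)\int_G\rho(w)\frac{\Gamma(x,w)}{|x-w|}\,dw\,dx\lesssim L^{1+\varepsilon}N.\tag{3.9}$$

Let $\rho^\#:=(\rho1_{B_3})^*$. We claim that, if $x,w\in G$ and $\Gamma(x,w)\le N^3$, then
$$\frac1{4\pi}\int_{|y-x|<|w-x|}\frac{\rho(y)}{|y-x|}\,dy\le2\ln(2+\rho^\#(x))+cL^{0.99}.\tag{3.10}$$

Assume this for the moment, and let $x\in G\cap B_{1/2}$. Let $R_*$ be the supremum of $|w-x|$ over all $w$ as in the claim, or zero if there is none. Then (3.10) controls the potential generated in $B_{R_*}(x)$, while all points of $G$ farther away have $\Gamma(x,w)>N^3$. Therefore
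$$U(x)-2\ln(2+\rho^\#(x))\lesssim L^{0.99}+N^{-3}\int_G\frac{\rho(w)\Gamma(x,w)}{|x-w|}\,dw+\int_{B_1\setminus G}\frac{\rho(w)}{|x-w|}\,dw.$$
We integrate against $\rho$ and use (3.7) and (3.9). By (3.5) and (B2), replacing $\rho^\#$ by $\rho$ costs at most $cL^{1/2+\varepsilon}$. This gives (3.4), so it remains to prove (3.10).

**Selection of scales.** We move the good point to the origin and use $x,y$ as integration variables again. Put $R:=|w|$, $e:=w/R$ and $s(x):=\operatorname{dist}(x,\mathbb Re)/|x|$. With $r_k:=2^{-k}$, define
$$\theta_k:=r_k\int\frac{\rho}{\max\{|x|,r_k\}^2},\qquad\eta_k:=\frac1{r_k}\int_{r_k/8<|x|<8r_k}\rho s^2.$$
If $\vartheta$ is associated with $\rho$ as in Lemma 3.3, then $\theta_k=8\pi\int_{r_k}^\infty\vartheta(t)\,r_kt^{-2}\,dt$. So that lemma, (3.8) and the bound on $\Gamma$ give
$$\sum_k(\theta_k+\theta_k^2)\lesssim LN,\qquad\sum_{8r_k\le R}\eta_k\lesssim N^3.\tag{3.11}$$
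In particular, any $n$ dyadic shells contribute at most $c(nLN)^{1/2}$ to $U(0)$. The ball of radius $r_*:=(2+\rho^\#(0))^{-1/2}$ contributes at most $c$.

Consider the indices with $r_*\le r_k\le\min\{R/8,L^{-10}\}$. This leaves out $O(\ln L)$ shells of $B_R\setminus B_{r_*}$. Let $\lambda:=L^{-1/50}$, and delete the indices with $\eta_k>\lambda^2$. The number of deleted indices and the number of remaining intervals of consecutive indices are both at most $cN^3L^{1/25}$.

Discard the intervals shorter than $3L^{9/10}$. By (3.11), we can shorten each of the others by at most $L^{9/10}$ at both ends so that its two end indices satisfy
$$\eta_k\lesssim N^3L^{-9/10},\qquad\theta_k^2\lesssim NL^{1/10}.\tag{3.12}$$
We call the resulting intervals *windows*. All shells outside the windows contribute at most $cN^2L^{0.97}$.

**The test field.** Fix a window $[k_1,k_2]$. Put $a:=r_{k_2}$, $b:=r_{k_1}$ and $\varrho:=\rho1_{\{a<|x|<b\}}$, and from now on let $\vartheta$ be associated with $\varrho$. Define
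$$X(x):=\frac x{|x|}-\omega(x)e,\qquad\omega(x):=\max\Big\{-1,\min\Big\{1,\frac{2x\cdot e}{|x|}\Big\}\Big\}.$$
Then $|X|\lesssim s$, and $\omega$ is locally constant where $s<\sqrt3/2$.

Let $\zeta$ be a cutoff equal to $1$ for $a\le|x|\le b$ and vanishing unless $a/2<|x|<2b$, with $|\nabla\zeta|\lesssim1/|x|$. By (3.6) and $b\le L^{-10}$, the right-hand side of (B1) for $\zeta X$ is bounded by a constant. Using (3.11)–(3.12) to estimate $\int\rho\operatorname{div}(\zeta X)$, we find
$$\mathcal P(\zeta X)\le8\pi\int_0^\infty\vartheta\,\frac{dt}t+cL^{9/10}.\tag{3.13}$$

We now bound $\mathcal P(\zeta X)$ from below. Call a pair $(x,y)$ *close* if $|x-y|\le4^{-160}\max\{|x|,|y|\}$, and *far* otherwise.

**First estimate: far pairs.** For these pairs,
$$|K_{\zeta X}|\lesssim H(x,y):=\frac{\zeta(x)s(x)+\zeta(y)s(y)}{\max\{|x|,|y|\}^2}.$$
The Cauchy–Schwarz inequality and (3.11) give
$$\iint\rho\rho H\lesssim\sum_{k=k_1}^{k_2}\theta_k(\theta_k\eta_k)^{1/2}\lesssim N^{3/2}(LN)^{3/4}\le L^{9/10}.\tag{3.14}$$

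Let $\phi$ be the angle between $x$ and $y$. The quantity $c(s(x)^2+s(y)^2)$ bounds $1-\cos\phi$ if $x\cdot e$ and $y\cdot e$ have the same sign, and it bounds $1+\cos\phi$ otherwise. Also $K_0\le2/|x-y|^2$ and $|x-y|^2=(|x|+|y|)^2-2|x||y|(1+\cos\phi)$. Hence far pairs in the support of $\varrho$ satisfy
$$K_0(x,y)\le\frac{2\cdot1_{\{(x\cdot e)(y\cdot e)<0\}}}{(|x|+|y|)^2}+cH(x,y).$$
Subtracting the two inequalities of Lemma 3.3, we obtain
$$\frac1{8\pi}\iint_{\rm close}\varrho\varrho K_0\ge2\pi\int_0^\infty\vartheta^2\frac{dt}t-cL^{9/10}.\tag{3.15}$$

For close pairs we use (3.2) in the form
$$K_{\zeta X}\ge\zeta(y)K_0-\zeta(y)|K_{\omega e}|-c\,s(x)\frac{|\zeta(x)-\zeta(y)|}{|x-y|^2}.\tag{3.16}$$
Since $K_0\ge0$, the first term is bounded below by means of (3.15). We estimate the other two.

**Second estimate: close pairs away from the line.** We have $|K_{\omega e}|\lesssim1/(|y||x-y|)$, and this kernel vanishes on close pairs with $s(y)<1/2$.

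Let $k\in[k_1,k_2]$, $r_k/2\le|x_0|\le2r_k$ and $s(x_0)\ge1/2$. Let $B^j$ be the ball about $x_0$ of radius $4^{-j}r_k/100$, for $0\le j\le150$. Then $\rho(B^0)\lesssim\eta_kr_k\le\lambda^2r_k$, and $I(B^0)\lesssim LN\theta_kr_k$ by (3.6).

If $x$ lies in the double of $B^{j+1}$ and $y\notin B^j$, then $|y|\lesssim|x-y|$. So the mass outside $B^j$ generates a potential of at most $cU(0)\le cLN$ at $x$. Lemma 3.2, with $c\lambda$ in place of $\lambda$, and (3.6) now give
$$I(B^{j+1})\lesssim\lambda\big(I(B^j)+(\eta_k+L^{-10}\theta_k)LNr_k\big).$$
Since $\lambda^{150}=L^{-3}$, iteration yields $I(B^{150})\lesssim(\lambda\eta_k+L^{-3}\theta_k)LNr_k$. Boundedly many sets $B^{150}\times B^{150}$ cover the relevant pairs at scale $r_k$. Therefore
$$\iint_{\rm close}\rho\rho\,\zeta(y)|K_{\omega e}|\lesssim1+\lambda LN\sum_{k=k_1}^{k_2}\eta_k.\tag{3.17}$$

**Third estimate: the ends of the window.** The last term of (3.16) occurs only for $r_k/4<|x|,|y|<4r_k$ with $k\in\{k_1,k_2\}$. There it is at most $cs(x)/(r_k|x-y|)$.

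Put $\tau:=N^{1/2}L^{-3/20}$, and let $A$ be the part of this shell where $s>\tau$. By (3.12), $\rho(A)\lesssim\tau^4r_k$. By (3.6) and Lemma 3.2,
$$I(B_{4r_k})\lesssim LN\theta_kr_k,\qquad I(A)\lesssim\tau^2LN\theta_kr_k.$$
The contribution of this term is thus at most
$$\frac c{r_k}\big(\tau I(B_{4r_k})+I(A,B_{4r_k})\big)\lesssim\tau LN\theta_k\lesssim N^2L^{9/10}.\tag{3.18}$$

**Conclusion.** Combining (3.13)–(3.18), we obtain
$$\int_0^\infty(\vartheta^2-4\vartheta)\frac{dt}t\lesssim\mathcal R:=N^2L^{9/10}+\lambda LN\sum_{k=k_1}^{k_2}\eta_k.$$
Now $8\vartheta-\vartheta^2\le16$, $\vartheta=0$ on $(0,a)$, and $\vartheta(t)=\vartheta(b)b/t$ for $t>b$. Hence
$$4\int_0^\infty\vartheta\,\frac{dt}t\le\int_0^\infty(8\vartheta-\vartheta^2)\frac{dt}t+c\mathcal R\le16\ln\frac ba+32+c\mathcal R.$$
So the window contributes at most $4\ln(b/a)+c\mathcal R$ to $U(0)$.

We sum over the windows. The main terms give at most $4\ln(1/r_*)=2\ln(2+\rho^\#(0))$. The errors give at most $c(N^5L^{0.94}+N^4L^{0.98})$. This proves (3.10). ∎

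## 4 A Sublinear Bound for the Free Energy

Fix $\kappa\ge0$ and $M>0$, and define
$$E(u,v):=\int_\Omega\Big(\tfrac12|\nabla v|^2+\tfrac\kappa4v^4-uv+u\ln u-u\Big).$$
Constants in this section depend only on $\Omega,\kappa,M$.

**Theorem 4.1.** *Let $u\in H^1(\Omega)\cap C^0(\overline\Omega)$ be positive in $\overline\Omega$, with $\int_\Omega u\le M$. Let $v\in H^2(\Omega)$ solve*
$$-\Delta v+\kappa v^3=u+f\ \text{ in }\Omega,\qquad\partial_{\mathbf n}v=0\ \text{ on }\partial\Omega.\tag{4.1}$$
*Put $h:=\ln u-v$, and let*
$$\Lambda\ge2+\|v\|^4+\int_\Omega\big(|\nabla v|^2+\kappa v^4+u\ln(2+u)+f^2+u|\nabla h|^2\big).\tag{4.2}$$
*Then, with $\gamma:=\varepsilon/4$ and $a:=\int_\Omega(u-\Lambda)_+$,*
$$-E(u,v)\lesssim\Lambda^{1-\gamma},\tag{4.3}$$
$$\int_\Omega uv\lesssim a^{1/5}\Lambda+\Lambda^{3/4}.\tag{4.4}$$
*Moreover, for all $x_0\in\overline\Omega$ and $r>0$,*
$$v\ge-c\Lambda^{1/2},\qquad\int_{\Omega\cap B_r(x_0)}(|\nabla v|^2+\kappa v^4)\lesssim r(\Lambda+\ln^2r).\tag{4.5}$$

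*Proof.* Testing (4.1) by $v$ gives
$$\int_\Omega uv=\int_\Omega(|\nabla v|^2+\kappa v^4)+O(\Lambda^{3/4}).\tag{4.6}$$
The negative part of $v$ is a weak Neumann subsolution of $-\Delta z+z=|f|+|v|$. Since $H^2(\Omega)\subset L^\infty(\Omega)$, the first bound in (4.5) follows.

**Reflection.** There is $R_0>0$ such that every $x_0\in\overline\Omega$ admits a map $\Phi:B_{R_0}\to\overline\Omega$ of the following kind. Away from the boundary, $\Phi(x)=x_0+x$. Near the boundary, we take the folded normal coordinates $(y',y_3)\mapsto\xi(y')-|y_3|\mathbf n(\xi(y'))$, where $\xi$ parametrizes $\partial\Omega$. The induced metric is block diagonal and Lipschitz. After an affine change of variables, $\Phi(0)=x_0$ and the metric is Euclidean at $0$.

The map $\Phi$ is at most two-to-one, and $\Omega\cap B_{r/c}(x_0)\subset\Phi(B_r)\subset B_{cr}(x_0)$. We keep the same letters for pulled-back functions. By the Neumann condition, $v\in H^2(B_{R_0})$, and
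$$-\operatorname{div}(\mathsf A\nabla v)=J(u+f-\kappa v^3).\tag{4.7}$$
Here $\mathsf A$ and the Jacobian $J$ are uniformly positive and Lipschitz, with $\mathsf A(0)=\mathrm{Id}$ and $J(0)=1$.

Let $X$ be Lipschitz and vanish outside $B_{R_0}$. We multiply (4.7) by $X\cdot\nabla v$, use $u\nabla v=\nabla u-u\nabla h$, and integrate by parts. This yields
$$\Big|\mathcal T(v,X)+\int\big(\tfrac\kappa4v^4-u\big)\operatorname{div}X\Big|\lesssim\int(|X|+|x||\nabla X|)(|\nabla v|^2+\kappa v^4+u)+\int|X|\big(|f||\nabla v|+u|\nabla h|\big).\tag{4.8}$$

**First estimate: monotonicity.** In (4.8) take $X=\zeta x/\max\{|x|,r\}$, where $r\le R_0/2$ and $\zeta$ is a cutoff equal to $1$ on $B_{R_0/2}$. The integrand on the left equals $(\frac12|\nabla v|^2+\frac34\kappa v^4-3u)/r$ in $B_r$. It equals $((\partial_rv)^2+\frac12\kappa v^4-2u)/|x|$ in $B_{R_0/2}\setminus B_r$. Thus
$$\frac1r\int_{B_r}(|\nabla v|^2+\kappa v^4)\lesssim\Lambda+\int_{B_{R_0/2}}\frac u{\max\{|x|,r\}}.$$
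Let $\Theta$ be the supremum of the left-hand side over radii in $[r,R_0]$. Testing (4.7) with a cutoff gives
$$u(B_t)/t\lesssim\Theta^{1/2}+t^{1/2}(\Theta^{3/4}+\Lambda^{1/2})\quad\text{for }r\le t\le R_0/2.$$
Summing over dyadic $t$, we find $\Theta\lesssim\Lambda+\Theta^{1/2}(1+|\ln r|)+\Theta^{3/4}$. This proves (4.5).

By (4.6), we may now assume that $\Lambda$ is large. Put $L:=2\Lambda$ and $r_0:=L^{-80}$. Choose maps $\Phi_i$ such that the sets $\Phi_i(B_{r_0/2})$ cover $\Omega$ and the sets $\Phi_i(B_{8r_0})$ have bounded overlap. By (4.5) and Poincaré's inequality on dyadic balls, the mean of $v$ over each $B_{4r_0}$ is $O(\Lambda^{1/2}\ln\Lambda)$.

**Second estimate: the quartic term and $h$.** Testing (4.1) by the truncation of $v$ at the levels $\pm\Lambda^{3/4}$ gives $\kappa\int_{\{|v|\le\Lambda^{3/4}\}}v^4\lesssim\Lambda^{3/4}$. Poincaré's inequality on the balls $B_{4r_0}$ shows that $|\{|v|>\Lambda^{3/4}\}|\lesssim r_0^2$. Since $\|v\|_6^4\lesssim\Lambda^2$, Hölder's inequality yields
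$$\kappa\int_\Omega v^4\lesssim\Lambda^{3/4}.\tag{4.9}$$

Next, $\|e^{h/2}\|_{H^1}^2=\int_\Omega e^{-v}u(1+\frac14|\nabla h|^2)\lesssim\Lambda e^{c\sqrt\Lambda}$, and $\|u\|_{(H^1)^*}\lesssim\Lambda^{3/2}$ by (4.1). Hence
$$\int_\Omega u(h-\Lambda)_+\le e^{-\Lambda/2}\int_\Omega ue^{h/2}\le e^{-\Lambda/4}.\tag{4.10}$$

**Rescaling.** In the $i$-th chart, let $\tilde v,\tilde h,\tilde u,\tilde f$ be the functions $v$, $h$, $r_0^2u$, $r_0^2(f-\kappa v^3)$ evaluated at $r_0x$. We also evaluate $\mathsf A$ and $J$ at $r_0x$. On $B_8$, set
$$d:=|\nabla\tilde v|^2+\Lambda\tilde u+r_0^{-1/2}\big(\tilde f^2+\tilde u|\nabla\tilde h|^2+\tilde u(\tilde h-\Lambda)_+\big),\qquad Z_i:=\int_{B_8}d,\qquad m_i:=\int_{B_8}\tilde u.$$
We have $\int_{B_8}(\tilde f^2+\tilde u|\nabla\tilde h|^2)=r_0\int_{B_{8r_0}}((f-\kappa v^3)^2+u|\nabla h|^2)$ and $\|f-\kappa v^3\|^2\lesssim\Lambda^3$. With (4.5) and (4.10), this gives
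$$\sum_ir_0Z_i\lesssim\Lambda,\qquad\Lambda m_i\le Z_i\lesssim\Lambda(1+m_i).\tag{4.11}$$

Let $\rho:=J\tilde u1_{B_4}$, with potential $U$. Test the equation $-\operatorname{div}(\mathsf A\nabla\tilde v)=J(\tilde u+\tilde f)$ by $U$ times a cutoff equal to $1$ on $B_4$. We obtain
$$\int\rho U=\|\nabla U\|^2\lesssim\int_{B_8}(|\nabla\tilde v|^2+\tilde f^2)\lesssim\min\{\Lambda,Z_i\}.\tag{4.12}$$

Let $z\in H_0^1(B_4)$ solve $-\Delta z=\operatorname{div}((\mathsf A-\mathrm{Id})\nabla\tilde v)+J\tilde f$. Then
$$\|\nabla z\|^2\lesssim\min\{1,r_0^{1/2}Z_i\},\qquad\int\rho|z|\le\|\nabla U\|\,\|\nabla z\|\lesssim r_0^{1/4}Z_i.$$
The function $W:=\tilde v-U-z$ is harmonic in $B_4$. Its mean is $O(\Lambda^{1/2}\ln\Lambda)$, and $\|\nabla W\|\lesssim\Lambda^{1/2}$. Thus $|W|+|\nabla W|\le\Lambda^{2/3}$ in $B_3$.

We claim that (B1)–(B2) hold with $\nu:=c(d+r_0^{-1/2}|\nabla z|^2+r_0^{-1/4}\rho|z|)$, so that $Z\lesssim Z_i$. Indeed, apply (4.8) with $\kappa$ replaced by $0$ and $f$ by $f-\kappa v^3$. After rescaling, it reads
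$$\Big|\mathcal T(\tilde v,X)-\int\rho\operatorname{div}X\Big|\lesssim\int(|X|+r_0|\nabla X|)\,d.$$
Furthermore,
$$|\mathcal T(\tilde v,X)-\mathcal T(U+W,X)|\lesssim r_0^{1/4}\int|\nabla X|\big(|\nabla\tilde v|^2+r_0^{-1/2}|\nabla z|^2\big),$$
and $\mathcal T(U+W,X)=\mathcal P(X)-\int\rho\nabla W\cdot X$. Since $r_0^{1/4}=L^{-20}$, this proves (B1). Condition (B2) follows from $\ln(2+\rho)\le U+2\Lambda+(\tilde h-\Lambda)_++|z|$ in $B_3$.

**Summation.** In every chart,
$$\int_{B_{1/2}}\rho\big(U-2\ln(2+\rho)\big)_+\lesssim L^{-\varepsilon/4}Z_i.$$
In view of (4.11), this follows from (3.3) if $m_i\le L^{-\varepsilon}$, from (4.12) if $m_i\ge L^{\varepsilon/2}$, and from (3.4) in the remaining case.

Replacing $U$ by $\tilde v$ costs at most $c\Lambda^{-1/3}Z_i$. We multiply by $r_0$, use $\rho(x)\le u(r_0x)$, and sum over $i$. This gives
$$\int_\Omega uv\le2\int_\Omega u\ln(2+u)+c\Lambda^{1-\gamma}.$$
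By (4.6) and (4.9), $E=\int_\Omega(u\ln(2+u)-\frac12uv)+O(\Lambda^{3/4})$. This proves (4.3).

Finally, put $\eta:=a^{4/5}+\Lambda^{-1}$. If $m_i\le\eta$, then $\int_{B_1}\rho U\lesssim\eta^{1/4}Z_i$ by (3.3). If $m_i>\eta$, then $\Phi_i(B_{8r_0})$ carries at least $r_0\eta/c$ of the integral of $(u-\Lambda)_+$, because $\Lambda r_0^2\ll\eta$. So there are at most $ca/(r_0\eta)$ such indices, and (4.12) applies to each of them. Altogether,
$$\int_\Omega uv\lesssim(\eta^{1/4}+a/\eta)\Lambda+\Lambda^{2/3},$$
which implies (4.4). ∎

## 5 Blow-up for the State System

*Proof of Theorems 2.2 and 2.3.* We may assume $T\le1$ and $\delta\le1$. Consider a strong solution on $[0,T]$ with $\|\sigma_0-\bar\sigma\|_p<\delta$. All constants below are independent of this solution.

The functions $u:=\chi^2\sigma$ and $v:=\chi\varphi$ satisfy
$$\beta\partial_tv-\Delta v+\kappa v^3=u+q,\qquad\partial_tu-\operatorname{div}(u\nabla h)=g,\tag{5.1}$$
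where $h=\ln u-v$, $\kappa=\chi^{-2}$, $q=\chi\mu+v$ and $-cu\le g\le c(1+u)$. We put $\bar u:=\chi^2\bar\sigma$. System (1.5) is (5.1) with $\kappa=0$, $q=-v$ and $g=0$. In both cases, (4.1) holds at almost every time, with $f:=q-\beta\partial_tv$.

**First estimate.** Gronwall's lemma bounds $\int_\Omega u$. For bounded times, the Neumann heat semigroup maps $L^1$ to $L^2$ with norm at most $ct^{-3/4}$. By comparison, it follows that
$$\|v(t)\|\lesssim1+\int_0^t\|q\|.$$

For the tumor system, write $\mu=\mu_1+\mu_2$, where $\mu_1$ solves the Neumann problem $\alpha\partial_t\mu_1-\Delta\mu_1=S_1$, $\mu_1(0)=\mu_0$. By (A3), we get in the same way $\|\mu_1(t)\|\lesssim1+\int_0^t(\|\mu\|+\|v\|)$. Moreover, $\alpha\mu_2-\Delta\int_0^t\mu_2=\varphi_0-\varphi$. Testing this by $\mu_2$ gives $\alpha\|\mu_2\|_{L^2(Q_t)}\le\|\varphi-\varphi_0\|_{L^2(Q_t)}$.

For both systems, Gronwall's lemma now yields
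$$\sup_{t\le T}\big(\|u(t)\|_1+\|v(t)\|\big)+\|q\|_{L^2(Q)}\le c.\tag{5.2}$$

**Second estimate.** We show that for each $a_0>0$ there are $k,\delta,T_0>0$ such that
$$\int_\Omega(u(t)-k)_+\le a_0\quad\text{for }t\le T_0.\tag{5.3}$$

The function $z:=v-v_0$ solves $\beta\partial_tz-\Delta z+\kappa(v^3-v_0^3)=\tilde q$, where $\|\tilde q\|_{L^1(Q_t)}\lesssim\sqrt t$ by (5.2). Testing by the truncation of $z$ at $\pm1$ gives
$$\int_{Q_t\cap\{|z|<1\}}|\nabla z|^2\lesssim\sqrt t.\tag{5.4}$$

Let $b(u):=ku/(k+u)$ and $\psi(z):=(1-z^2)_+^3$. Then
$$\begin{aligned}\frac d{dt}\int_\Omega b\psi={}&-\int_\Omega(\nabla u-u\nabla v)\cdot(b''\psi\nabla u+b'\psi'\nabla z)+\int_\Omega gb'\psi\\&-\frac1\beta\int_\Omega\nabla z\cdot(b'\psi'\nabla u+b\psi''\nabla z)+\frac1\beta\int_\Omega b\psi'\big(\tilde q-\kappa(v^3-v_0^3)\big).\end{aligned}$$
We have $b''<0$ and $(\psi')^2\lesssim\psi$. The functions $b$, $ub'$, $u^2b''$ and $(b')^2/b''$ are bounded by a constant $c_k$. Thus the term $|b''|\psi|\nabla u|^2$ absorbs all other occurrences of $\nabla u$, and
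$$\frac d{dt}\int_\Omega b\psi\ge-c_k\Big(1+\|\tilde q\|_1+\int_{\{|z|<1\}}|\nabla z|^2\Big).$$

By (5.4), $\int_\Omega b(u(t))\ge\int_\Omega b(u_0)-c_k\sqrt t$, whereas $\int_\Omega u(t)\le\int_\Omega u_0+ct$. The function $u-b(u)=u^2/(k+u)$ is $1$-Lipschitz and dominates $(u-k)_+$. Hence
$$\int_\Omega(u(t)-k)_+\le\int_\Omega\frac{\bar u^2}{k+\bar u}+c\delta+c_k\sqrt t.$$
Choosing first $k$, and then $\delta$ and $T_0\le T$, proves (5.3).

**Third estimate.** Let $\Lambda(t)$ be $k$ plus the right-hand side of (4.2). Put
$$\Lambda_0:=\int_\Omega\big(|\nabla v|^2+\kappa v^4+u\ln(2+u)\big),\qquad y(t):=-E(u(t),v(t))+\frac1{2\beta}\int_0^t\|q\|^2.$$
By (5.1), $E'=\int_\Omega(f\partial_tv-u|\nabla h|^2+gh)$, and $f\partial_tv\le(q^2-f^2)/(2\beta)$. The bounds on $g$, together with (4.5), (4.6) and (5.2), give
$$\int_\Omega gh\lesssim1+\int_\Omega u\big(\ln(2+u)+|v|\big)\lesssim\Lambda_0+\Lambda^{3/4}.$$
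Consequently, $y'\ge2c_1\Lambda-c_2\Lambda_0-c_k$, with $c_1,c_2>0$ independent of $a_0$ and $k$. On the other hand, (4.4) and (5.3) imply
$$\Lambda_0\le4E+4\int_\Omega uv+c\le4E+c\big(a_0^{1/5}\Lambda+\Lambda^{3/4}\big).$$

We now fix $a_0$ small, which also fixes $k,\delta,T_0$. Then $y'\ge c_1\Lambda-c(1+E_+)$. Since $v_0$ is fixed and $u_0$ is bounded in $L^p$, we have $y(0)\ge-c$. Gronwall's lemma gives $y\ge-c$, and thus $E\le c$, on $[0,T_0]$. By (4.3), we conclude that
$$y'\ge c_1\Lambda-c\ge c_3y_+^{1+\gamma}-c\quad\text{a.e. in }(0,T_0),$$
with $c_3>0$.

Since $y$ is finite up to time $T_0$, this superlinear inequality forces $y\le c$ on $[0,T_0/2]$. Integrating the first inequality, we arrive at
$$\int_0^{T_0/2}\Lambda(t)\,dt\le c.\tag{5.5}$$

**Fourth estimate.** It suffices to prove (2.1) for small $r$. Put $\tau:=r^{7/3}$ and $m(t):=\int_\Omega u\zeta^2$, where $\zeta$ is a standard cutoff equal to $1$ on $B_r(x_0)$ and supported in $B_{2r}(x_0)\subset\Omega$. The second equation of (5.1) gives $m'\ge-cr^{-1}\sqrt{m\Lambda}-cm$. By (5.5),
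$$m(0)\lesssim m(t)+\tau r^{-2}=m(t)+r^{1/3}\quad\text{for }t\le\tau.$$

Again by (5.5), we can choose $t<\tau$ at which (4.1) holds and $\Lambda(t)\lesssim1/\tau$. From (5.2) and (5.5) we get $\|v(t)-v_0\|\lesssim\sqrt\tau$, whence $\|v(t)\|_{L^2(B_{2r}(x_0))}\lesssim\sqrt\tau$. Also, $\kappa\int_{B_{2r}(x_0)}v(t)^4\lesssim r/\tau$ by (4.5). Testing (4.1) by $\zeta^2$, we obtain
$$m(t)=\int_\Omega\big(-v\Delta\zeta^2+(\kappa v^3-f)\zeta^2\big)\lesssim r^{-1/2}\tau^{1/2}+r^{1/2}+r^{3/2}\tau^{-1/2}\lesssim r^{1/3}.$$
This proves (i).

**Genericity.** Inequality (2.1) extends to all points of the $L^p$-closure of $\mathcal D_T$ at distance less than $\delta$ from $\bar\sigma$. If $p<9/8$, choose $s\in(8/3,3/p)$. The functions $\bar\sigma+n^{-1}|x-x_0|^{-s}$ converge to $\bar\sigma$ in $L^p$, and each of them violates (2.1) as $r\to0$. Since $\bar\sigma$ was arbitrary, the closure of $\mathcal D_T$ has empty interior in $L^p_+$. This proves (ii). ∎

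*Proof of Theorem 2.4.* Define $u,v,\kappa$ as above, and assume $\chi^2m_*\le1$. Now (4.1) holds with $f=\chi\mu+v$. The mass of $u$ and the mean value $v_\Omega$ are conserved. The function $y:=-\chi^2\mathcal F$ satisfies
$$y=-E+\tfrac12\|v\|^2+O(1),\qquad y'=D:=\chi^2\|\nabla\mu\|^2+\int_\Omega u|\nabla h|^2.$$

We first estimate the mean value $f_\Omega$. Define $\ell\in\mathbb R$ by $\kappa\ell^3=f_\Omega$, and test (4.1) by approximations of $\operatorname{sign}(v-\ell)$. This gives
$$\tfrac\kappa4\|v-\ell\|_3^3\le\kappa\|v^3-\ell^3\|_1\le1+\|f-f_\Omega\|_1.$$
Since $|v_\Omega|\le\chi$, Jensen's and Poincaré's inequalities imply $\|f\|\lesssim1+\|\nabla\mu\|+\|v\|$.

Let $\Lambda$ be the right-hand side of (4.2). Since $y\ge0$ and $\kappa>0$, we have $\Lambda\lesssim1+D+\int_\Omega uv$. For $m_*$ small, (4.4) with $a\le\chi^2m_*$ gives $\Lambda\lesssim1+D$. Then (4.3) yields $y\lesssim(1+D)^{1-\gamma}$.

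For $K$ large, it follows that $y^{1+\gamma}\lesssim y'$ on $[0,T]$. Hence $T\lesssim y(0)^{-\gamma}$. ∎
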